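\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\USp}{USp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{unnumberedtheorem}{Theorem}

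\begin{document}
\title{Class numbers and unipotent Selmer dimensions in polynomial depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an unconditional bound for the depth needed in the Chabauty--Kim method. Let $X$ be any smooth projective curve of genus $g\geq2$ over a number field $k$, and let $p$ be an odd prime of good reduction. Let $\cN$ be the product of $p$, the root discriminant of $k$ and the primes below the bad places of $X$. We prove that the global Selmer scheme has smaller dimension than the local one at some depth $n\leq\cN^{C(g)}$, where $C(g)$ is effectively computable from the genus alone. For $k=\Q$, the Chabauty--Kim locus is therefore finite at every depth $n\geq \cN^{C(g)}$. We also prove that the quotient of the two dimensions is $1/2+O(n^{-1/2})$. This sharpens the non-effective theorems of Martin for CM curves and of Zehavi for curves over $\Q$. The main step turns Minkowski's class number bound into an effective estimate for a module over a noncommutative Iwasawa algebra.
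\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $k$ be a number field of degree $\kappa$, and let $X/k$ be a smooth projective geometrically connected curve of genus $g\geq2$ with a base point $b\in X(k)$. Its Jacobian $J$ is arbitrary. Let $p$ be an odd prime above which $X$ has good reduction, and let $T$ be a finite set of places of $k$ that includes the bad places and those dividing $p\infty$. We write $G_{k,T}$ for the Galois group of $k$ with ramification restricted to $T$, and $G_v$ for the absolute Galois group of $k_v$. From the lower central series $U=U^1\supset U^2\supset\cdots$ of the $\Q_p$-pro-unipotent \'etale fundamental group of $(X_{\bar k},b)$ we form
$$U_n=U/U^{n+1},\qquad L_n=U^n/U^{n+1},\qquad d_n=\dim L_n,\qquad D_n=\dim U_n.$$
The Selmer scheme $H^1_f(G_{k,T},U_n)$ parametrizes the classes that are crystalline at all $v\mid p$. We study the quotient
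$$q_n=\frac{\dim H^1_f(G_{k,T},U_n)}{\dim\prod_{v\mid p}H^1_f(G_v,U_n)}.$$
Kim's dimension inequality \cite[Conjecture~1]{Kim09} is the assertion $q_n<1$. When $k=\Q$, it implies that the Chabauty--Kim locus $X(\Q_p)_n\supset X(\Q)$ is finite.

Our aim is to say how large $n$ has to be. We measure the ramification by
$$\cN=|\Delta_k|^{1/\kappa}\prod_{\ell\in T_0}\ell,$$
where $\Delta_k$ is the discriminant of $k$ and $T_0$ is the set of primes below the finite places in $T$. In particular $\cN\geq p\geq 3$.

\begin{unnumberedtheorem}[Theorem~\ref{main}]
For every $\varepsilon>0$ there is an effectively computable $C(g,\varepsilon)$, independent of $X$, $k$, $p$ and $T$, such that
$$\sum_{n\leq x}\left|q_n-\frac12\right|\leq\varepsilon x+\cN^{C(g,\varepsilon)}\qquad\text{for all }x\geq1.$$
In particular, there is an effectively computable $C(g)$ such that
$$\dim H^1_f(G_{k,T},U_n)<\dim\prod_{v\mid p}H^1_f(G_v,U_n)\qquad\text{for some }n\leq\cN^{C(g)}.$$
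For every $n\geq\cN^{C(g)}$ the localization map between these schemes is not dominant, and if $k=\Q$ then $X(\Q_p)_n$ is finite.
\end{unnumberedtheorem}

If the exponent may depend on $p$ and $\kappa$, we obtain a power saving.

\begin{unnumberedtheorem}[Theorem~\ref{rate}]
For fixed $X$, $k$, $p$ and $T$,
$$q_n=\frac12+O(n^{-1/2}).$$
Moreover, there is an effectively computable $C'=C'(g,p,\kappa)$ such that, for all $x\geq1$,
$$\sum_{n\leq x}\left|q_n-\frac12\right|\leq\cN^{C'}\sqrt x,\qquad
\#\{n\leq x:q_n\geq1\}\leq\cN^{C'}\log(2x).$$
\end{unnumberedtheorem}

The constant in $O(n^{-1/2})$ is not effective. So, although the depths at which the inequality fails are finite in number and effectively sparse, we do not bound the largest of them. This does not affect the finiteness of $X(\Q_p)_n$, for which one good depth is enough. Our exponents are also very large, and we have not tried to reduce them.

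Coates and Kim \cite{CK10} used Iwasawa theory to treat the metabelian quotient of $U$ for curves over $\Q$ with CM Jacobian. Martin \cite[Theorem~4.4]{Mar26}, whose paper is our starting point, proved $\limsup q_n\leq1/2$ for curves with CM Jacobian over any number field. Zehavi \cite[Theorem~1.4 and Corollary~1.5]{Zeh26} then removed the CM hypothesis for $k=\Q$, by proving
$$\dim H^2(G_{\Q,T},L_n)=O\big(d_n\,n^{-1/(2g^2+g+1)}\big).$$
Zehavi also reports a proposed proof of an averaged estimate over $\Q$, cited there as [Yap26], which we have not seen. The proofs in \cite{Mar26} and \cite{Zeh26} start from non-zero elements that annihilate a torsion Iwasawa module or its generators. They use only the existence of such elements, and give no bound for the depth. The explicit results for general curves in \cite{Bet23} and \cite{BCL22} assume the Bloch--Kato conjecture. As far as we know, a bound for the depth in terms of $\cN$ is new even in the CM case. Our second theorem also extends Zehavi's to every number field, improves the exponent to $1/2$, and adds the matching lower bound.

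We use class numbers in place of annihilators. Let $M$ be the second Iwasawa cohomology of $\Z_p(1)$ along the $p$-division tower of $J$, induced up to $\GSp_{2g}(\Z_p)$. Minkowski's bound controls the coinvariants $M_H$ for open subgroups $H$. Over a commutative Iwasawa algebra, Jensen's formula would convert this into a bound for the zeros of a characteristic power series. This argument breaks down for $\GSp_{2g}(\Z_p)$, because a module with finite coinvariants need not be torsion \cite{BH97}. Harris's asymptotic formula \cite{Har00} does detect torsion from deep layers, but its error term depends on the module.

Our substitute is an iteration. A subgroup $H$ of level about $p^{6s}$ is commutative to high precision. A count of monomials then shows that, if $M_H/p^{js}$ is much smaller than $j$ copies of $M_H/p^s$, certain large quotients of $M$ fall short of their trivial bound by a fixed proportion (Lemma~\ref{count}). A one-variable Jensen argument, carried out in an abelian subquotient, transfers this saving to the coinvariants of a deeper subgroup (Lemma~\ref{jensen}). We start with $p^s$ a power of $\cN$, each step multiplies $s$ by a constant, and a bounded number of steps is needed. This is why the final bound is polynomial.

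Section~\ref{weights} bounds the multiplicities of irreducible representations in $L_n$. Section~\ref{iwasawa} contains the iteration. In Section~\ref{cohom} we deduce estimates for $H^2$ and prove the two theorems.

\section{Symplectic Lie weights}\label{weights}
\subsection{Setup}\label{setup}
Put $e=2g^2+g=\dim\Sp_{2g}$ and $d=e+1=\dim\GSp_{2g}$. Unless we say otherwise, constants implied by $\ll$ and $O(\cdot)$ are effectively computable and depend only on $g$. We write $\len$ for the length of a $\Z_p$-module, and $h^i(W)=\dim H^i(G_{k,T},W)$.

A symplectic basis of $T_pJ$ gives a homomorphism
$$\rho:G_{k,T}\longrightarrow\Gamma:=\GSp_{2g}(\Z_p)$$
whose multiplier is the cyclotomic character. We need no further information about its image. For a partition $\nu=(\nu_1\geq\dots\geq\nu_g\geq0)$ of size $|\nu|$, let $V_\nu$ be the irreducible representation of $\Sp_{2g}$ with highest weight $\nu$. For $n\equiv|\nu|\pmod2$, let $V_{\nu,n}$ be its extension to $\GSp_{2g}$ on which a scalar $z$ acts by $z^n$. We view it as a Galois representation through $\rho$, so that $V_{\nu,n}^\vee(1)\simeq V_{\nu,2-n}$.

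The graded Lie algebra $\bigoplus_nL_n$ is the free Lie algebra on $V_pJ$ modulo the symplectic relation. Hence the Galois action on $L_n$ comes from an algebraic representation of $\GSp_{2g}$ defined over $\Q$, say
$$L_n\simeq\bigoplus_\nu V_{\nu,n}^{\oplus m_n(\nu)}.$$
By \cite[Proposition~4.4]{Fil13}, its character on $\Sp_{2g}(\C)$ is
\begin{equation}\label{char}
\chi_n(u)=\frac1n\sum_{a\mid n}\mu(a)P_{n/a}(\Tr u^a),\qquad P_m(y+y^{-1})=y^m+y^{-m},
\end{equation}
where $\mu$ is the M\"obius function. Taking $u=1$ gives $\lambda^n/n\ll d_n\ll\lambda^n/n$, where $\lambda=g+\sqrt{g^2-1}$.

We also fix coordinates on $\Gamma$. Let $E_1,\dots,E_e$ be the endomorphisms $v\mapsto\langle v,w\rangle w$ of $\Z_p^{2g}$, where $w$ runs over the basis vectors and the sums of two distinct basis vectors. They have square zero and form a basis of $\mathfrak{sp}_{2g}(\Z_p)$. Together with $E_d=\mathrm{Id}$ they form a basis of $\mathfrak{gsp}_{2g}(\Z_p)$. For $m\geq1$, let $\Gamma_m$ be the kernel of reduction modulo $p^m$ on $\Gamma$, and put $\gamma_{i,m}=\exp(p^mE_i)$. Then $[\Gamma:\Gamma_m]\leq p^{md}$, and
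\begin{equation}\label{abelian}
\Gamma_m/\Gamma_{2m}\simeq(\Z/p^m)^d\quad\text{with basis }\gamma_{1,m},\dots,\gamma_{d,m}.
\end{equation}
Since $\gamma_{i,m+1}=\gamma_{i,m}^p$, it follows that the $\gamma_{i,m}$ topologically generate $\Gamma_m$.

Let $\bfm=(m_1,\dots,m_d)$ be a tuple of integers and $s\geq1$ an integer. We call $(\bfm,s)$ \emph{admissible} if $5s\leq m_i\leq7s$ for all $i$. Let $H_\bfm$ be the closed subgroup generated by the $\gamma_{i,m_i}$, and put $|\bfm|=\sum_im_i$. By \eqref{abelian},
$$\Gamma_{7s}\subset H_\bfm\subset\Gamma_{5s},\qquad[\Gamma:H_\bfm]\leq p^{|\bfm|}.$$
We call a pro-$p$ group \emph{$s$-commutative} if all its commutators lie in the closed subgroup generated by $p^{2s}$-th powers. The group $H_\bfm$ is $s$-commutative, since its commutators lie in $\Gamma_{10s}$ and $\gamma_{i,9s}=\gamma_{i,7s}^{p^{2s}}$. Similarly, $\Gamma_2$ is $1$-commutative.

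\subsection{Multiplicities}
Without the exponential factor, the next bound is due to Zehavi \cite{Zeh26}. We gain this factor by moving the orthogonality integral off the compact group.

\begin{lemma}\label{mult}
For all $n\geq1$ and all $\nu$,
$$m_n(\nu)\ll d_n\,n^{-e/2}\exp(-|\nu|/\sqrt n)\dim V_\nu.$$
\end{lemma}
\begin{proof}
Let $\tau=n^{-1/2}$ and $y=\mathrm{diag}(\exp(\tau)I_g,\exp(-\tau)I_g)$. Let $\pi_\nu$ denote the action on the complex form of $V_\nu$. Schur orthogonality gives
$$\int_{\USp(2g)}\chi_n(uy)\,\pi_\nu(u^{-1})\,du=\frac{m_n(\nu)}{\dim V_\nu}\,\pi_\nu(y).$$
The operators $\pi_\nu(u^{-1})$ are unitary and $\pi_\nu(y)$ has the eigenvalue $\exp(\tau|\nu|)$. It therefore suffices to show that $\int|\chi_n(uy)|\,du\ll\lambda^nn^{-1-e/2}$.

For $t\in\C$, let $\sigma(t)\geq1$ be the larger modulus of the two roots of $z^2-tz+1$. Then $|P_m(t)|\leq2\sigma(t)^m$, $\sigma(t)\leq|t|+1$, and
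\begin{equation}\label{ellipse}
\sigma(t)+\sigma(t)^{-1}=\tfrac12\big(|t-2|+|t+2|\big).
\end{equation}
We have $|\Tr((uy)^a)|\leq2g\exp(a\tau)$. So the terms of \eqref{char} with $a\geq2$ contribute at most $2(2g+1)^{n/2}\exp(\sqrt n)$, which is acceptable because $\sqrt{2g+1}<\lambda$.

For the term $a=1$, let $w$ be the trace of the upper left $g\times g$ block of $u$. Then $t=\Tr(uy)=w\exp(\tau)+\bar w\exp(-\tau)$. Put $\xi=g-|\re w|\in[0,g]$, so that $|\re t|\leq2g-2\xi+O(1/n)$ and $(\im t)^2\ll1/n$. The right side of \eqref{ellipse} is non-decreasing in $|\re t|$, so it is at most
$$\max(|\re t|,3)+O(1/n)\leq2g-\xi/g+O(1/n).$$
By the concavity of $\operatorname{arcosh}$, we get $\log\sigma(t)\leq\log\lambda-\xi/(2g^2)+O(1/n)$, and hence $|P_n(t)|\ll\lambda^n\exp(-n\xi/(2g^2))$. Finally, $4\xi$ is the squared Hilbert--Schmidt distance from $u$ to $\{\pm1\}$. A ball of radius $\delta$ in $\USp(2g)$ has measure $O(\delta^e)$, so $\int\exp(-n\xi/(2g^2))\,du\ll n^{-e/2}$.
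\end{proof}

For an integer $R\geq1$ and a finite set $I\subset\Z$, define
$$\Sigma(R,I)=\sum_{n\in I}\ \sum_{\substack{|\nu|<R\\|\nu|\equiv n\ (2)}}\dim V_\nu\cdot h^2(V_{\nu,n}).$$

\begin{lemma}\label{transfer}
If $x\geq1$ and $I$ is a set of integers in $[x,2x)$, then
$$\sum_{n\in I}\frac{h^2(L_n)}{d_n}\ll x^{-e/2}\sum_{i\geq1}\exp(-i/2)\,\Sigma\big(i\lceil\sqrt x\rceil,I\big).$$
\end{lemma}
\begin{proof}
Insert Lemma~\ref{mult} in $h^2(L_n)=\sum_\nu m_n(\nu)h^2(V_{\nu,n})$, and group together the $\nu$ with $(i-1)\lceil\sqrt x\rceil\leq|\nu|<i\lceil\sqrt x\rceil$.
\end{proof}

\section{Effective Iwasawa estimate}\label{iwasawa}
\subsection{The Iwasawa module and class numbers}
Let $\Lambda=\Z_p\llbracket\Gamma\rrbracket$, a Noetherian ring on which $G_{k,T}$ acts by left multiplication through $\rho$. Put
$$M=H^2(G_{k,T},\Lambda(1)).$$
We let $\gamma\in\Gamma$ act on $M$ through right multiplication by $\gamma^{-1}$ on $\Lambda$.

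Since $p$ is odd, $G_{k,T}$ has $p$-cohomological dimension at most $2$, and its cohomology with finite $p$-primary coefficients is finite \cite[(8.3.18), (8.3.20)]{NSW08}. Hence $M$ is compact and $H^2$ is right exact on compact modules. Choosing a finite presentation, we obtain $H^2(G_{k,T},Q(1))\simeq(M\otimes_{\Z_p}Q)_\Gamma$ for every $\Lambda$-module $Q$ that is finitely generated over $\Z_p$. In particular, for $H\subset\Gamma$ open,
\begin{align}
M_H/p^N&\simeq H^2\big(G_{k,T},(\Z/p^N)[\Gamma/H](1)\big),\label{coinv}\\
h^2(V_{\nu,n})&=\dim\Hom_\Lambda(M,V_{\nu,2-n}).\label{hom}
\end{align}
The groups \eqref{coinv} are finite. By Nakayama's lemma, $M$ is finitely generated over $\Z_p\llbracket H\rrbracket$ for every open $H$. For an admissible pair $(\bfm,s)$ and $N\geq1$, define
$$\theta(\bfm,N)=\frac{\len(M_{H_\bfm}/p^N)}{Np^{|\bfm|}}.$$
We will need $\theta(\bfm,s)$ to be small. Class numbers give this only when $N$ is a large multiple of $s$.

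\begin{lemma}\label{class}
Let $j\geq1$ be an integer, and let $(\bfm,s)$ be admissible with $s\geq j\log_p\cN$. Then $\theta(\bfm,js)\leq8d\kappa/j$.
\end{lemma}
\begin{proof}
Put $H=H_\bfm$ and $N=js$. The orbits of $G_{k,T}$ on $\Gamma/H$ correspond to fields $F$ with
$$k(J[p^{5s}])\subset F\subset\widetilde F:=k(J[p^{7s}]),\qquad\sum_F[F:\Q]=\kappa[\Gamma:H]\leq\kappa p^{|\bfm|}.$$
By \eqref{coinv} and Shapiro's lemma, $M_H/p^N\simeq\bigoplus_FH^2(G_{F,T},\mu_{p^N})$. Kummer theory and \cite[(8.3.11)]{NSW08} give an exact sequence
$$0\to\operatorname{Pic}(\mathcal O_{F,T})/p^N\to H^2(G_{F,T},\mu_{p^N})\to\bigoplus_{w\mid T}\operatorname{Br}(F_w)[p^N].$$
The middle term therefore has length at most $\log_ph_F+Nt_F$, where $h_F$ is the class number of $F$ and $t_F$ is the number of its finite places above $T$.

The field $F$ contains $\mu_{p^{5s}}$, so $[F_w:\Q_\ell]\geq5s/\log_p\ell$ for every place $w\mid\ell$. For $\ell\neq p$ this holds because the residue field has more than $p^{5s}$ elements, and for $\ell=p$ because $(p-1)p^{5s-1}\geq5s$. Summing over $\ell\in T_0$ gives $t_F\leq[F:\Q]\log_p\cN/(5s)$. Thus $Nt_F\leq s[F:\Q]$.

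By Minkowski's theorem, every ideal class of $F$ contains an integral ideal of norm at most $|\Delta_F|^{1/2}$. Hence $h_F\leq\zeta_F(2)|\Delta_F|\leq2^{[F:\Q]}|\Delta_F|$. The extension $\widetilde F/k$ is Galois and unramified outside $T$. At a place $w$ with ramification index $e_w$, its different has exponent at most $e_w-1+w(e_w)$ \cite[III, \S6]{Ser79}. The different thus divides $[\widetilde F:k]\prod_{\ell\in T_0}\ell$. So the root discriminant of $\widetilde F$, and hence that of $F$, is at most $\cN[\widetilde F:k]\leq\cN p^{7sd}$. Altogether,
$$\log_ph_F+Nt_F\leq(1+\log_p\cN+7sd+s)[F:\Q]\leq8ds[F:\Q].$$
Summing over $F$ proves the lemma.
\end{proof}

\subsection{Counting monomials}
In this subsection $d$ may be any positive integer. Let $H$ be an $s$-commutative pro-$p$ group with topological generators $\gamma_1,\dots,\gamma_d$, and put $\beta_i=\gamma_i-1$. In $\Z_p\llbracket H\rrbracket$, let $\fa$ be the augmentation ideal, $\fj=(p^s)+\fa$ and $\fm=(p)+\fa$. For a finitely generated left $\Z_p\llbracket H\rrbracket$-module $A$, we consider the abelian groups
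$$A[N;a_1,\dots,a_d]=A\big/\big(p^NA+\beta_1^{a_1}A+\dots+\beta_d^{a_d}A\big).$$
All parameters in the next lemma are positive integers.

\begin{lemma}\label{count}
The following estimates hold.
\begin{enumerate}
\item[(a)] $\len A[s;a_1,\dots,a_d]\leq a_1\cdots a_d\len(A_H/p^s)$.
\item[(b)] If $j$ divides $a$, then
$$\len A[js;a,\dots,a]\leq a^d\Big((1-j^{-d})\,j\len(A_H/p^s)+j^{-d}\len(A_H/p^{js})\Big).$$
\item[(c)] If $s=1$ and $\len(A/\fm^rA)<\binom{r+d}{d+1}$, then
$$\len A[a_0;a_1,\dots,a_d]\leq r^{d+2}\,\frac{a_0a_1\cdots a_d}{\min(a_0,\dots,a_d)}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
The $\beta_i$ generate $\fa$ as a left ideal and as a right ideal, and $\fa\fj=\fj\fa$. The set of $\gamma\in H$ with $\gamma-1\in\fj^2\fa$ is a closed subgroup. It contains all $p^{2s}$-th powers by the binomial theorem, hence all commutators. Therefore
\begin{equation}\label{commute}
\beta_i\beta_l-\beta_l\beta_i\in\fj^2\fa.
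\end{equation}
It follows that $\gr A=\bigoplus_i\fj^iA/\fj^{i+1}A$ is a graded module over the commutative ring $(\Z/p^s)[Z_0,\dots,Z_d]$, where $Z_0,Z_1,\dots,Z_d$ act as $p^s,\beta_1,\dots,\beta_d$. It is generated by its degree zero part $A_H/p^s$, whose length we call $l_0$. The subgroup $p^{sa_0}A+\sum_i\beta_i^{a_i}A$ is closed, so the filtration induced on the quotient is separated. Passing to graded groups gives
\begin{equation}\label{graded}
\len A[sa_0;a_1,\dots,a_d]\leq\len\big(\gr A/(Z_0^{a_0},\dots,Z_d^{a_d})\gr A\big).
\end{equation}
Part (a) is the case $a_0=1$.

For (b), let $n_i$ be the number of monomials of degree $i$ in $d+1$ variables. For $i\geq1$, the group $\fj^{i-1}\fa/\fj^i\fa$ is spanned by the words of length $i$ in $p^s,\beta_1,\dots,\beta_d$ other than $(p^s)^i$. By \eqref{commute}, reordering such a word changes it by an element of $\fj^i\fa$. Each of these words maps $\fj A$ into $\fj^i\fa A$, so
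$$\len(\fj^{i-1}\fa A/\fj^i\fa A)\leq(n_i-1)l_0.$$
Now $A/(\fa A+\fj^jA)=A_H/p^{js}$ and $\fj^{j-1}\fa\subset\fj^j$. Since $n_0=1$, we obtain
$$\len(A/\fj^jA)\leq\len(A_H/p^{js})+\sum_{i=0}^{j-1}(n_i-1)l_0.$$
This bounds the part of $\gr A$ in degrees less than $j$. The monomials of degree at least $j$ with all exponents less than $j$ number $j^{d+1}-\sum_{i<j}n_i$. Each contributes at most $l_0$, so
$$\len\big(\gr A/(Z_0^j,\dots,Z_d^j)\gr A\big)\leq(j^{d+1}-j)l_0+\len(A_H/p^{js}).$$
Replacing $Z_1^j,\dots,Z_d^j$ by their $(a/j)$-th powers multiplies this length by at most $(a/j)^d$. Together with \eqref{graded}, this proves (b).

In (c) we have $\fj=\fm$, and $\binom{r+d}{d+1}\leq r^{d+1}$ is the number of monomials of degree less than $r$. By hypothesis, $\gr A$ is then generated by at most $r^{d+1}$ elements of degree zero, each killed by a non-zero polynomial $f$ of degree less than $r$. The space $\F_p[Z_0,\dots,Z_d]/(f,Z_0^{a_0},\dots,Z_d^{a_d})$ is spanned by the monomials that are divisible neither by any $Z_i^{a_i}$ nor by the leading monomial of $f$. There are at most $r\,a_0\cdots a_d/\min_ia_i$ of them, and \eqref{graded} gives (c).
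\end{proof}

To compare subgroups of different levels, we will use the following consequence of the binomial theorem. In any commutative ring,
\begin{equation}\label{binom}
y\equiv z\pmod p\quad\Longrightarrow\quad y^{a+N}\in(p^N,z^a).
\end{equation}
It applies, in either order, to the elements $\gamma^{p^t}-1$ and $(\gamma-1)^{p^t}$ of $\Z_p[\gamma]$.

\subsection{Choosing a deeper layer}
The quotients in Lemma~\ref{count}(b) are not coinvariants, so the lemma cannot be iterated directly. The coinvariants at a prescribed layer can be abnormally large, as happens when a characteristic power series has a cyclotomic factor. The next lemma finds a layer where this effect is small. Put $\omega_t(Y)=(1+Y)^{p^t}-1$.

\begin{lemma}\label{jensen}
Let $A$ be a finitely generated $\Z_p\llbracket Y\rrbracket$-module killed by $p^N$, and let $K\geq N\geq1$ be integers. There is an integer $t$ with $K\leq t<2K$ such that
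$$\frac{\len(A/\omega_tA)}{p^t}\leq\Big(1+\frac{2N}K\Big)\frac{\len(A/Y^KA)}K.$$
\end{lemma}
\begin{proof}
Let $v$ be the valuation on $\overline\Q_p$ with $v(p)=1$. We first recall a standard formula. Let $B$ be a finitely generated torsion $\Z_p\llbracket Y\rrbracket$-module with no non-zero finite submodule and with characteristic power series $f$. If $\phi$ is a distinguished polynomial prime to $f$, then
\begin{equation}\label{resultant}
\len(B/\phi B)=\sum_{\phi(y)=0}v(f(y)).
\end{equation}
To see this, embed $B$ with finite cokernel in an elementary module and apply the snake lemma.

Put $h=\len(A/Y^KA)/K$ and $A'=Y^{K-1}A$. The lengths of $Y^iA/Y^{i+1}A$ do not increase with $i$, so $\len(A'/YA')\leq h$ and $\len(A/A')\leq Kh$. Write $A'/YA'$ as a sum of cyclic groups, and lift its generators and relations. This exhibits $A'$ as a quotient of the cokernel $B$ of a square matrix whose determinant $f$ satisfies $v(f(0))\leq h$. The module $B$ is torsion with characteristic power series $f$. It has no non-zero finite submodule, since its projective dimension is at most one.

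For $u\geq1$, the polynomial $\phi_u=\omega_u/\omega_{u-1}$ has degree $r_u=p^u-p^{u-1}$, and its roots have valuation $1/r_u$. Factor $f=f_uf_u^*$, where $f_u$ is the distinguished polynomial formed from the zeros of $f$ of valuation $1/r_u$. The integers $h_u=v(f_u(0))$ satisfy $\sum_uh_u\leq h$. Let $B^*\subset B$ be the submodule of elements killed by a power of $f_u^*$. Then $B^*$ and $B/B^*$ have no non-zero finite submodules, and their characteristic power series are $f_u^*$ and $f_u$.

If $y$ is a root of $\phi_u$ and $z$ is a zero of $f_u^*$, then $v(y)\neq v(z)$, so $v(y-z)\leq v(z)$. Hence $v(f_u^*(y))\leq v(f_u^*(0))\leq h$, and \eqref{resultant} gives $\len(B^*/\phi_uB^*)\leq r_uh$. Next, \eqref{resultant} with $\phi=Y$ and Nakayama's lemma show that $B/B^*$ is generated by $h_u$ elements. Its quotient by $(p^N,\phi_u)$ thus has length at most $Nr_uh_u$. Since $p^N$ kills $A'$, we conclude that
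$$\len(A'/\phi_uA')\leq r_u(h+Nh_u).$$
The factorization $\omega_t=Y\phi_1\cdots\phi_t$ now gives
$$\frac{\len(A/\omega_tA)}{p^t}\leq\frac{Kh}{p^t}+h+N\sum_{u\leq t}\frac{r_u}{p^t}h_u.$$
For $t\geq K$ the first term is at most $h/K$. Since $\sum_{t\geq u}r_u/p^t=1$, the average of the last term over $K\leq t<2K$ is at most $Nh/K$. The lemma follows.
\end{proof}

\begin{prop}\label{step}
Let $(\bfm,s)$ be admissible, let $j\geq2$ be an integer, and put $K=12dj^{d+1}s$. There is an admissible pair $(\bfm',K)$ with
$$\theta(\bfm',K)\leq\exp(j^{-d}/4)\Big((1-j^{-d})\,\theta(\bfm,s)+j^{-d}\,\theta(\bfm,js)\Big).$$
\end{prop}
\begin{proof}
Let $\Theta$ denote the expression in large parentheses. Put $N=js$ and $\eta=N/K=j^{-d}/(12d)$. We use the generators $\gamma_i=\gamma_{i,m_i}$ of $H_\bfm$. Since $\Gamma_{4K}/\Gamma_{8K}$ is an abelian $p$-group, the elements $Y_i=\gamma_i^{p^{4K}}-1$ act as commuting nilpotent operators on the finite group $A=M_{\Gamma_{8K}}/p^N$.

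Let $a=p^{4K}(K+N)$, a multiple of $j$. By \eqref{binom}, $\beta_i^a\in(p^N,Y_i^K)$ in $\Z_p[\gamma_i]$. So $A/(Y_1^K,\dots,Y_d^K)A$ is a quotient of $M[N;a,\dots,a]$, and Lemma~\ref{count}(b) gives
$$\frac{\len\big(A/(Y_1^K,\dots,Y_d^K)A\big)}{K^d}\leq(1+\eta)^d\,p^{4Kd}\,Np^{|\bfm|}\,\Theta.$$
For $i=1,\dots,d$ in turn, apply Lemma~\ref{jensen} with the variable $Y_i$ to the module
$$A\big/\big(\omega_{t_1}(Y_1),\dots,\omega_{t_{i-1}}(Y_{i-1}),Y_{i+1}^K,\dots,Y_d^K\big)A,$$
and call the resulting integer $t_i\in[K,2K)$. With $m_i'=m_i+4K+t_i$, we obtain
$$\len\big(A/(\omega_{t_1}(Y_1),\dots,\omega_{t_d}(Y_d))A\big)\leq(1+2\eta)^d(1+\eta)^d\,Np^{|\bfm'|}\,\Theta.$$
The pair $(\bfm',K)$ is admissible because $m_i\leq7s\leq K$. Moreover, $\omega_{t_i}(Y_i)=\gamma_{i,m_i'}-1$ and $\Gamma_{8K}\subset H_{\bfm'}$, so the group on the left is $M_{H_{\bfm'}}/p^N$. Thus $\theta(\bfm',N)\leq\exp(3d\eta)\Theta=\exp(j^{-d}/4)\Theta$. Finally, $\theta(\bfm',K)\leq\theta(\bfm',N)$ because $N$ divides $K$.
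\end{proof}

\subsection{Main estimate}
For an integer $j\geq2$, put
$$C_j=2j\,(12dj^{d+1})^{\lceil4j^d\log j\rceil}.$$

\begin{theorem}\label{estimate}
For every integer $j\geq2$ there is an admissible pair $(\bfm,s)$ with
$$\theta(\bfm,s)\leq\frac{16d\kappa}j,\qquad p^s\leq\cN^{C_j}.$$
\end{theorem}
\begin{proof}
Start with $s=\lceil j\log_p\cN\rceil\leq2j\log_p\cN$ and $\bfm=(5s,\dots,5s)$. By Lemma~\ref{class}, $\theta(\bfm,s)\leq j\,\theta(\bfm,js)\leq8d\kappa$. As long as $\theta(\bfm,s)>16d\kappa/j$, replace $(\bfm,s)$ by the pair given by Proposition~\ref{step}.

At each such step Lemma~\ref{class} still applies, and gives $\theta(\bfm,js)\leq\theta(\bfm,s)/2$. The step therefore multiplies $\theta(\bfm,s)$ by at most
$$\exp(j^{-d}/4)(1-j^{-d}/2)\leq\exp(-j^{-d}/4).$$
Hence the process stops after at most $\lceil4j^d\log j\rceil$ steps. Each of them multiplies $s$ by $12dj^{d+1}$.
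\end{proof}

\section{Galois cohomology and Selmer dimensions}\label{cohom}
\subsection{From lengths to second cohomology}
As in the work of Fu \cite{Fu24} and Zehavi \cite{Zeh26}, we express multiplicities through the rank of a quotient module. Here many representations are treated at once. Given $R$ and $I$, let $\overline M$ be the image of the evaluation map
$$M\longrightarrow\bigoplus_{n,\nu}V_{\nu,2-n}\otimes\Hom_\Lambda(M,V_{\nu,2-n})^\vee,$$
where $(n,\nu)$ runs over the pairs in the definition of $\Sigma(R,I)$. Since $\Gamma$ is Zariski dense in $\GSp_{2g}$, the $V_{\nu,2-n}$ are absolutely irreducible and pairwise non-isomorphic representations of $\Gamma$. If $\overline M$ spanned a proper subspace, some non-zero element of one of the spaces $\Hom_\Lambda(M,V_{\nu,2-n})$ would vanish on $M$, which is absurd. So the compact module $\overline M$ is a lattice in the target, and by \eqref{hom},
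\begin{equation}\label{rank}
\len(\overline M/p^N\overline M)=N\,\Sigma(R,I).
\end{equation}

We record two relations. First, if $u\in\Sp_{2g}(\Z_p)$ satisfies $(u-1)^2=0$ as a matrix, then
\begin{equation}\label{unip}
(u-1)^R=0\quad\text{on }V_\nu\text{ for }|\nu|<R,
\end{equation}
because $V_\nu$ occurs in the $|\nu|$-th tensor power of the standard representation. Second, for $y_1,\dots,y_Q\in p\Z_p$ we have
\begin{equation}\label{central}
Y^{Q+N}\in\Big(p^N,\ \prod_{i=1}^Q(Y-y_i)\Big)\subset\Z_p[Y].
\end{equation}
Indeed, the remainder of $Y^{Q+N}$ on division by the product is an integral polynomial that is homogeneous of degree $Q+N$ in $Y,y_1,\dots,y_Q$ and has degree less than $Q$ in $Y$.

\begin{prop}\label{average}
For all integers $j\geq2$ and all $x\geq1$,
$$\sum_{n\leq x}\frac{h^2(L_n)}{d_n}\ll\frac\kappa j\Big(x+\cN^{9(e+2)C_j}\Big).$$
\end{prop}
\begin{proof}
Take $(\bfm,s)$ from Theorem~\ref{estimate}, and put $\theta=\theta(\bfm,s)$, $r=p^{9s}$ and $\beta_i=\gamma_{i,m_i}-1$. We claim that if $R,Q\geq r$ and $I$ lies in an interval of $Q$ consecutive integers, then
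\begin{equation}\label{box}
\Sigma(R,I)\leq2^d\,\theta R^eQ.
\end{equation}
Note that $R/p^{m_i}$ and $Q/p^{m_i}$ are at least $p^{2s}\geq2(s+2)$.

For $i\leq e$, the element $\gamma_{i,m_i}$ is the $p^{m_i}$-th power of $1+E_i\in\Gamma$. By \eqref{unip} and \eqref{binom}, we have $\beta_i^{a_i}\overline M\subset p^s\overline M$ for
$$a_i=\lceil R/p^{m_i}\rceil+s\leq2R/p^{m_i}.$$
For $i=d$, decompose $\overline M$ into eigenspaces for the scalars $\mu_{p-1}\subset\Gamma$. Each eigenspace involves one residue class of $n$ modulo $p-1$, hence at most $Q'=\lceil Q/(p-1)\rceil$ values of $n$. On $V_{\nu,2-n}$, the element $\gamma_{d,1}-1$ acts by a scalar in $p\Z_p$ that depends only on $n$. So \eqref{central} gives $(\gamma_{d,1}-1)^{Q'+s}\overline M\subset p^s\overline M$. By \eqref{binom}, we get $\beta_d^{a_d}\overline M\subset p^s\overline M$ for
$$a_d=\Big\lceil\frac{Q'+s}{p^{m_d-1}}\Big\rceil+s\leq\frac{3Q}{2p^{m_d}}+s+2\leq\frac{2Q}{p^{m_d}}.$$
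Thus $\overline M/p^s\overline M$ is a quotient of $M[s;a_1,\dots,a_d]$. By Lemma~\ref{count}(a), its length is at most $2^dR^eQ\,s\theta$. With \eqref{rank}, this proves \eqref{box}.

Now let $y\geq1$ be a power of $2$. Since $\Sigma(R,I)$ is non-decreasing in $R$, Lemma~\ref{transfer} and \eqref{box} give
$$\sum_{y\leq n<2y}\frac{h^2(L_n)}{d_n}\ll\theta\,y^{-e/2}\max(\sqrt y,r)^e\max(y,r)\leq\theta\big(y+y^{-e/2}r^{e+2}\big).$$
Summing over the powers of $2$ up to $x$ finishes the proof.
\end{proof}

\begin{prop}\label{sparse}
There is an effectively computable $C''=C''(g,p,\kappa)$ such that, for every $x\geq1$ and every set $I$ of integers in $[x,2x)$,
$$\sum_{n\in I}\frac{h^2(L_n)}{d_n}\leq\cN^{C''}\Big(1+\frac{\#I}{\sqrt x}\Big).$$
\end{prop}
\begin{proof}
Apply Theorem~\ref{estimate} with the least $j$ such that $16d\kappa/j<2^{-d-1}p^{-2d}/(d+1)!$, and put $r=p^{9s}$. Let $\fm$ be the maximal ideal of $\Z_p\llbracket\Gamma_2\rrbracket$. By \eqref{binom}, we have $(\gamma_{i,m_i}-1)^{a_i}\in(p^s)+\fm^r$ for $a_i=rp^{2-m_i}+s\leq2rp^{2-m_i}$. Since $p^r$ kills $M/\fm^rM$, Lemma~\ref{count}(a) for $H_\bfm$ gives
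\begin{align*}
\len(M/\fm^rM)&\leq\lceil r/s\rceil\len\big(M/(p^sM+\fm^rM)\big)\\
&\leq2^{d+1}p^{2d}\,\theta(\bfm,s)\,r^{d+1}<\binom{r+d}{d+1}.
\end{align*}
So Lemma~\ref{count}(c) applies to $H=\Gamma_2$ with the generators $\gamma_{i,2}$. For these generators,
\begin{equation}\label{footprint}
\len M[a_0;a_1,\dots,a_d]\leq r^{d+2}a_0\cdots a_d/\min(a_0,\dots,a_d).
\end{equation}
Let $R\geq1$, $Q=\#I\geq1$ and $N=\min(R,Q)$. By \eqref{unip} and \eqref{central}, $\overline M/p^N\overline M$ is a quotient of $M[N;R,\dots,R,Q+N]$. Hence \eqref{rank} and \eqref{footprint} give
$$\Sigma(R,I)\leq2r^{d+2}R^eQ/N\leq2r^{d+2}R^e(1+Q/R).$$
We conclude by Lemma~\ref{transfer} and the bound $r\leq\cN^{9C_j}$. The implied constant can be absorbed into the exponent because $\cN\geq3$.
\end{proof}

To treat a single $n$, we remove a central factor from an annihilator and use compactness. This device comes from \cite[Lemma~3.4]{Mar26} and \cite{Zeh26}. It is the only non-effective step in the paper.

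\begin{prop}\label{single}
We have $h^2(L_n)=O(d_n/\sqrt n)$, with a constant depending on $X$, $k$, $p$ and $T$.
\end{prop}
\begin{proof}
In this proof constants may depend on $M$. Put $\Lambda_2=\Z_p\llbracket\Gamma_2\rrbracket$ and $\beta_i=\gamma_{i,2}-1$. The group $\Gamma_2$ is uniform and $1$-commutative. By Lazard's theory, $\Lambda_2$ is a Noetherian domain whose elements are uniquely power series in the ordered monomials $\beta_1^{\alpha_1}\cdots\beta_d^{\alpha_d}$, and its $\fm$-adic graded ring is $\F_p[Z_0,\dots,Z_d]$; see \cite[Chapter~7]{DDMS99} and \cite[Section~3]{Ven02}. The image of a non-zero left ideal in $\Lambda_2/\fm^a$ therefore has length of order $a^{d+1}$ as $a\to\infty$. But \eqref{footprint} gives $\len(M/\fm^aM)=O(a^d)$. So $\Hom_{\Lambda_2}(M,\Lambda_2)=0$, which means that $M$ is torsion.

Choose finitely many generators of $M$ over $\Lambda_2$, and a non-zero $\delta_l\in\Lambda_2$ killing the $l$-th one. We have $\Gamma_2=\Gamma'\times(1+p^2\Z_p)$, where $\Gamma'=\Gamma_2\cap\Sp_{2g}(\Z_p)$ is $1$-commutative with generators $\gamma_{1,2},\dots,\gamma_{e,2}$. Let $\Lambda'=\Z_p\llbracket\Gamma'\rrbracket$, with maximal ideal $\fm'$. Expand $\delta_l$ in $\beta_1,\dots,\beta_e$ with coefficients in the factorial ring $\Z_p\llbracket\beta_d\rrbracket$. Write $\delta_l=f_l\delta_l'$, where $f_l$ is the greatest common divisor of these coefficients.

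Substituting $\beta_d=y$ defines a continuous map $y\mapsto\delta_l'(y)$ from $p\Z_p$ to $\Lambda'$, and this map never vanishes. By compactness, there is an $r'$ with $\delta_l'(y)\notin(\fm')^{r'}$ for all $l$ and $y$. The modules $A_{l,y}=\Lambda'/\Lambda'\delta_l'(y)$ then satisfy the hypothesis of Lemma~\ref{count}(c) for $\Gamma'$, with $(r',e)$ in place of $(r,d)$. The argument for \eqref{rank}, together with \eqref{unip}, gives
$$\sum_{|\nu|<R}\dim V_\nu\cdot\dim\Hom_{\Lambda'}(A_{l,y},V_\nu)\leq\frac{\len A_{l,y}[R;R,\dots,R]}R\leq(r')^{e+2}R^{e-1}.$$

On $V_{\nu,2-n}$ the element $\beta_d$ acts by $y_n=\exp(p^2(2-n))-1$. These numbers are distinct, so for all but finitely many $n$ no $f_l(y_n)$ is zero. For such $n$, evaluating homomorphisms at the generators of $M$ in \eqref{hom} gives
$$h^2(V_{\nu,n})\leq\sum_l\dim\Hom_{\Lambda'}(A_{l,y_n},V_\nu).$$
Hence $\Sigma(R,\{n\})=O(R^{e-1})$ uniformly in these $n$. Now apply Lemma~\ref{transfer} with $x=n$ and $I=\{n\}$.
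\end{proof}

\subsection{Dimension comparison}
The upper bound in the next lemma follows the argument of \cite[Section~4.2]{Mar26}, with the constants made uniform. The lower bound comes from counting equations.

\begin{lemma}\label{compare}
Put $\varepsilon_n=h^2(L_n)/(\kappa d_n)$. There is an effectively computable $c\geq1$, depending only on $g$, such that for all $n\geq1$,
$$-c\,(2/3)^n\leq q_n-\frac12\leq c\,(2/3)^n+c\sum_{i=1}^n2^{i-n}\varepsilon_i.$$
\end{lemma}
\begin{proof}
Let $v\mid p$. The weights of crystalline Frobenius and local duality show that $H^0(G_v,L_i)=0$ for all $i$ and $H^2(G_v,L_i)=0$ for $i\geq3$. In particular $h^0(L_i)=0$.

We use two standard facts about Selmer schemes \cite[Section~1]{Kim05}, \cite[Sections~2.2 and~3]{Bet23}. First, for $G=G_{k,T}$ or $G_v$, the affine scheme $H^1(G,U_n)$ is isomorphic to the product of $H^1(G,L_n)$ with the zero locus of the boundary morphism $H^1(G,U_{n-1})\to H^2(G,L_n)$. It is thus a closed subscheme of an affine space of dimension $\sum_{i\leq n}\dim H^1(G,L_i)$. Second, $H^1_f(G_v,U_n)$ is a closed subscheme of $H^1(G_v,U_n)$, isomorphic to the smooth scheme $\Res_{k_v/\Q_p}(U^{\dR}_{n,v}/F^0)$, where $U^{\dR}_{n,v}$ is the de Rham realization of $U_n$.

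The space $F^0D_{\dR}(L_i)$ is a quotient of $(F^0D_{\dR}(V_pJ))^{\otimes i}$, which has dimension $g^i$ over $k_v$. Therefore
\begin{equation}\label{local}
\dim H^1_f(G_v,U_n)=[k_v:\Q_p]\big(D_n-O(g^n)\big).
\end{equation}
This dimension is also at least $[k_v:\Q_p]g$, so the denominator of $q_n$ is $\gg\kappa D_n$ for all $n$.

A complex conjugation acts on $V_pJ$ as an involution with multiplier $-1$, hence with trace zero. Multiplying it by $\sqrt{-1}$ gives a symplectic matrix, and \eqref{char} shows that its trace on $L_i$ has absolute value at most $2\lambda^{i/2}\leq2g^i$. The global Euler characteristic formula \cite[Lemma~2]{Jan89} then gives
$$\sum_{i\leq n}\big(h^1(L_i)-h^2(L_i)\big)=\frac\kappa2D_n+O(\kappa g^n).$$
By the first fact,
$$\dim H^1_f(G_{k,T},U_n)\leq\sum_{i\leq n}h^1(L_i)=\frac\kappa2D_n+O(\kappa g^n)+\sum_{i\leq n}h^2(L_i).$$

For the lower bound, the first fact and Krull's principal ideal theorem show that $H^1(G_{k,T},U_n)$ has local dimension at least $\sum_{i\leq n}(h^1(L_i)-h^2(L_i))$ at the trivial class. By the local Euler characteristic formula, $H^1(G_v,U_n)$ lies in an affine space of dimension $[k_v:\Q_p]D_n+O(1)$. By \eqref{local}, the smooth subscheme $H^1_f(G_v,U_n)$ is cut out near the trivial class by $O([k_v:\Q_p]g^n)$ equations. Pulling these back for all $v\mid p$ and applying Krull's theorem again, we get
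$$\dim H^1_f(G_{k,T},U_n)\geq\frac\kappa2D_n-O(\kappa g^n).$$

It remains to divide by the local dimension. Since $g/\lambda<0.54$ and $\lambda>3$, we have $g^n/D_n\ll(2/3)^n$ and $d_i/D_n\ll(n-i+1)\lambda^{i-n}\ll2^{i-n}$.
\end{proof}

\begin{theorem}\label{main}
For every $\varepsilon>0$ there is an effectively computable $C(g,\varepsilon)$ such that
$$\sum_{n\leq x}\left|q_n-\frac12\right|\leq\varepsilon x+\cN^{C(g,\varepsilon)}\qquad\text{for all }x\geq1.$$
There is an effectively computable $C(g)$ such that $q_n<1$ for some $n\leq\cN^{C(g)}$. For every $n\geq\cN^{C(g)}$, the localization map
$$H^1_f(G_{k,T},U_n)\longrightarrow\prod_{v\mid p}H^1_f(G_v,U_n)$$
is not dominant, and if $k=\Q$ then $X(\Q_p)_n$ is finite.
\end{theorem}
\begin{proof}
By Lemma~\ref{compare} and Proposition~\ref{average}, for every $j\geq2$,
$$\sum_{n\leq x}\left|q_n-\frac12\right|\ll1+\sum_{n\leq x}\varepsilon_n\ll\frac xj+\cN^{9(e+2)C_j}.$$
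Choose $j$, in terms of $g$ and $\varepsilon$, so that the coefficient of $x$ is at most $\varepsilon$. The remaining constant can be absorbed into the exponent of $\cN$. This proves the first claim.

Take $\varepsilon=1/4$, and let $x$ be the least integer greater than $4\cN^{C(g,1/4)}$. The sum is then less than $x/2$, so $q_{n_0}<1$ for some $n_0\leq x\leq\cN^{C(g)}$, where $C(g)=C(g,1/4)+2$. The localization map in depth $n_0$ is not dominant. For $n\geq n_0$, the maps $H^1_f(G_v,U_n)\to H^1_f(G_v,U_{n_0})$ are surjective by the de Rham description, so the localization map in depth $n$ is not dominant either.

When $k=\Q$, a non-zero function on $U_n^{\dR}/F^0$ thus vanishes on the image of the Selmer scheme. By \cite[Theorem~1]{Kim09}, it pulls back to a non-zero analytic function on each residue disc of $X(\Q_p)$. Hence $X(\Q_p)_n$ is finite.
\end{proof}

\begin{theorem}\label{rate}
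We have $q_n=1/2+O(n^{-1/2})$, with a constant depending on $X$, $k$, $p$ and $T$. Moreover, there is an effectively computable $C'=C'(g,p,\kappa)$ such that, for all $x\geq1$,
$$\sum_{n\leq x}\left|q_n-\frac12\right|\leq\cN^{C'}\sqrt x,\qquad
\#\{n\leq x:q_n\geq1\}\leq\cN^{C'}\log(2x).$$
\end{theorem}
\begin{proof}
The first claim follows from Lemma~\ref{compare} and Proposition~\ref{single}. Let $B=\cN^{C''}$ be as in Proposition~\ref{sparse}. Summing that proposition over dyadic intervals gives $\sum_{n\leq x}\varepsilon_n\ll B\sqrt x$, and Lemma~\ref{compare} then gives the second claim.

For the third, let $c$ be as in Lemma~\ref{compare}, and call $i$ \emph{bad} if $\varepsilon_i>1/(16c)$. Let $y$ be a power of $2$, and let $I$ be the set of bad integers in $[y,2y)$. If $\sqrt y\geq32cB$, then Proposition~\ref{sparse} gives $\#I\leq32cB$. Otherwise $\#I\leq y\leq(32cB)^2$. So there are $O(B^2\log(2x))$ bad integers up to $x$.

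Applied to a single integer, the same proposition gives $\varepsilon_i\leq2B$ for all $i$. Put $w=\lceil\log_2(32cB)\rceil$. If the interval $(n-w,n]$ contains no bad integer, then
$$c\sum_{i\leq n}2^{i-n}\varepsilon_i\leq\frac18+4cB\,2^{-w}\leq\frac14.$$
For such $n$ we have $q_n<1$, unless $n$ is one of the $O(1)$ integers with $c\,(2/3)^n\geq1/4$. The number of $n\leq x$ with $q_n\geq1$ is therefore $O(wB^2\log(2x))=O(B^3\log(2x))$.
\end{proof}

\end{document}
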